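\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\proj}[1]{\lvert #1\rangle\langle #1\rvert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cmp}{cmp}

\title{The Memory Cost of Element Distinctness by Comparisons}
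\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Element distinctness asks whether $n$ keys are pairwise different. A quantum algorithm decides this with
$O(n)$ comparisons in logarithmic space, and with about $n^{2/3}$ comparisons in polynomial space. We show
that the improvement needs the space: every bounded-error quantum algorithm with $T$ comparisons and $S$
qubits satisfies $TS=\Omega(n/\log^{3}n)$. So in subpolynomial space the complexity is $n^{1-o(1)}$, and
Grover search is essentially optimal. This settles the case $S=n^{o(1)}$ of a tradeoff proposed by Buhrman
et al.\ in 2000, which stays open for larger $S$. For classical algorithms we prove
$TS=\Omega(n^{2}/\log^{2}n)$. This improves Yao's bound of 1988 and determines the classical tradeoff up to
the factor $\log^{2}n$. Both proofs follow pairs of close keys through nested scales.
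\end{abstract}

\section{Introduction}
\label{sec:intro}

With enough memory, a classical algorithm tests $n$ keys for distinctness by sorting them. With $S$ bits of
memory, sorting takes $T=\Theta(n^{2}/S)$ comparisons for $\log n\le S\le n/\log n$~\cite{BFK81,PR98}.
Borodin, Fischer, Kirkpatrick, Lynch, and Tompa conjectured that the distinctness test is just as
hard~\cite{BFK81}. The test has only one bit of output, so their method, which counts outputs, does not
apply to it. The first bound was $TS=\Omega(n^{3/2}\sqrt{\log n})$~\cite{BFM87}, and in 1988 Yao raised it
to $n^{2}/2^{O(\sqrt{\log n})}$~\cite{Yao94}. To our knowledge it has not been improved since.

Quantum algorithms need fewer comparisons. Grover search over the pairs uses $O(n)$ comparisons and
$O(\log n)$ qubits~\cite{Gro96}. The algorithm of Buhrman, D\"urr, Heiligman, H{\o}yer, Magniez, Santha,
and de~Wolf~\cite{BDH05} uses $\widetilde O(n/\sqrt{S})$ comparisons and $\widetilde O(S)$ qubits for
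$S\le\sqrt n$, and Ambainis's walk extends this to $S\le n^{2/3}$~\cite{Amb07}. Buhrman et al.\ proposed the
matching bound $T^{2}S\ge n^{2-o(1)}$ as a quantum analog of Yao's theorem. The best published lower bound
for general comparison algorithms is $T=\Omega(n^{2/3})$~\cite{AS04}, which does not involve the space. It
leaves open that $n^{2/3}$ comparisons and logarithmically many qubits suffice. This leads to our question:
\emph{Can a quantum algorithm with little memory test distinctness with polynomially fewer comparisons than
Grover search?}

\paragraph{Problem.}
Determine the number of comparisons that element distinctness requires of a quantum algorithm with
$n^{o(1)}$ qubits, and of a classical algorithm with $S$ bits.

\subsection{Our Results}

The answer to the question is no. Our model allows arbitrary channels between comparisons, including
measurements and resets, and assumes no symmetry of the algorithm.

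\begin{theorem}[Quantum Tradeoff]
\label{thm:quantum}
Every bounded-error quantum algorithm that decides element distinctness on $n$ keys with $T$ comparisons
and $S$ qubits satisfies $TS=\Omega(n/\log^{3}n)$.
\end{theorem}

Together with the algorithms above, this gives the following.

\begin{corollary}
\label{cor:small}
In polylogarithmic space, the quantum comparison complexity of element distinctness is
$\widetilde\Theta(n)$. In space $S=n^{o(1)}$ it is $n^{1-o(1)}$, so $T^{2}S\ge n^{2-o(1)}$ holds there. For
fixed $0<\delta<1/3$, an algorithm with $n^{1-\delta}$ comparisons needs $n^{\delta-o(1)}$ qubits, and
$n^{2\delta+o(1)}$ qubits suffice.
\end{corollary}

The same plan, carried out for branching programs, makes the loss in Yao's bound polylogarithmic.

\begin{theorem}[Classical Tradeoff]
\label{thm:classical}
Every bounded-error randomized comparison branching program that decides element distinctness on $n$ keys
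in time $T$ and space $S$ satisfies $TS=\Omega(n^{2}/\log^{2}n)$. For $S\le n$, it satisfies
$TS=\Omega\bigl(n^{2}/\log^{2}(2n/S)\bigr)$.
\end{theorem}

Table~\ref{tab:bounds} compares the bounds. We do not prove the tradeoff of Buhrman et al.\ for polynomial
$S$, where the square of Theorem~\ref{thm:quantum} has $S^{2}$ in place of $S$. We also do not remove the
last two logarithms from the classical conjecture.

\begin{table}[!htb]
\centering
\caption{Element distinctness by comparisons, with $S$ in the ranges given in the text.}
\label{tab:bounds}
\begin{tabular}{l|ccc}
\toprule
 & earlier lower bound & this paper & upper bound\\
\midrule
quantum, polylogarithmic $S$ & $\Omega(n^{2/3})$ & $\widetilde\Omega(n)$ & $O(n)$\\[2pt]
quantum, general $S$ & $\Omega(n^{2/3})$ & $\Omega\bigl(n/(S\log^{3}n)\bigr)$ & $\widetilde O(n/\sqrt S)$\\[2pt]
classical & $n^{2}/\bigl(S\,2^{O(\sqrt{\log n})}\bigr)$ & $\Omega\bigl(n^{2}/(S\log^{2}n)\bigr)$ & $O(n^{2}/S)$\\
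\bottomrule
\end{tabular}
\end{table}

\subsection{Overview}

Let the keys be independent and uniform in $[0,1]$. A correct algorithm must notice when two neighboring
keys are made equal. So it has to find its way to pairs at distance about $1/n$, and we show that it does so
slowly.

Our plan resembles that of Wang's lower bound for the movement of sorting in rounds~\cite[Section~4.3]{Wan26}.
That proof works with a nested sequence of scales. It bounds the number of compared pairs that are close at
one scale, and it shows that such a pair is close at the next scale with little more than the probability
given by chance. There the algorithm is limited by its rounds. Here it is limited by its memory, so we cut
the computation into \emph{windows} and charge $S$ bits for the state that enters each window, as Yao
does~\cite{Yao94}. Longer windows go with finer scales.

\paragraph{The Quantum Bound.}
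Fix a scale $g$ and a position $b$, and change the oracle so that it reports $x_b$ as tied with all keys in
$(x_b,x_b+g]$. The \emph{weight} of a window is, roughly, the sum over $b$ of the squared distances by which
these changes move its final state, for the worst state entering the window. We show that a window of
length $t$ has weight at most $\rho\,t^{2}g$, where $\rho=\widetilde O(S^{2})$, as long as $t^{2}g$ is not too
small. The whole computation must have weight $\Omega(n)$ at scale $1/n$, which gives the theorem.

Doubling a window multiplies its weight by at most $4$. So we need that dividing the scale by $4$ divides the
weight by almost $4$. If the finer scale kept a random quarter of the positions $b$, the matrix Chernoff
bound would give this, with an additive term proportional to the logarithm of the dimension, which is at
most $S$. In~\cite{Wan26}, the corresponding randomness comes from positions that have not been compared
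within their block. A quantum window can touch every position in superposition, so we need a substitute.

The substitute is a polynomial identity. Keep each position $b$ with probability $\eta$, work at scale $g$,
and hold the product $u=\eta g$ fixed. Then a trace moment that measures the weight is a polynomial in $g$ of
low degree (Lemma~\ref{lem:moment}). For large $g$ the positions are truly subsampled, and the matrix
Chernoff bound controls the polynomial. At $g=u$ nothing is subsampled, and the polynomial is the moment at
the finer scale. Chebyshev's extremal inequality carries the bound from the first range to this point
(Lemma~\ref{lem:finer}).

\paragraph{The Classical Bound.}
A classical window touches few keys, and each new key falls into a uniformly random gap between the earlier
ones. This gives an exact identity for the factorial moments of the number of compared pairs that remain
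adjacent (Lemma~\ref{lem:gaps}). Yao's induction loses a constant factor per scale, and therefore uses only
about $\sqrt{\log n}$ scales. With the identity we can afford $\log n$ scales.

Section~\ref{sec:prelims} fixes the models, and Section~\ref{sec:close} defines the weight.
Sections~\ref{sec:quantum} and~\ref{sec:classical} prove the two theorems, and Section~\ref{sec:discussion}
describes what remains open.

\subsection{Related Work}

The results closest to Theorem~\ref{thm:quantum} concern algorithms that read the values of the keys.
Aaronson lists the quantum tradeoff in that model as an open problem~\cite{Aar21}. Magniez and
Zur~\cite{MZ26} prove the tight tradeoff for algorithms that are symmetric under permutations of the values,
and Ding and Zhandry~\cite{DZ26} simplify their proof. This class contains the algorithms that only test
equality. Comparisons of order are not invariant under these permutations, so their result does not cover
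our model. Ours does not cover value queries.

Most other quantum tradeoffs are for problems with long outputs, such as sorting~\cite{KSW07} and finding
many collisions~\cite{HM23}. For short outputs, tradeoffs were recently proved for problems designed for the
purpose~\cite{HHL26,GJX26}. Classically, reading values is provably stronger than comparing
them~\cite{BCM13}, and the lower bounds with value queries are only slightly superlinear~\cite{BSSV03}.

Our tools have earlier sources. The weight refines the hybrid argument~\cite{BBBV97}. Low degree in a
parameter of the input distribution is the basis of the collision lower bound~\cite{AS04}, a form of the
polynomial method~\cite{BBC01}, and Chebyshev extrapolation appears in~\cite{BCWZ99,KSW07}. Polynomial
inequalities have been applied to moments of random matrices in~\cite{CDX24,CGTV24}. Bounding the worst
incoming state by a high moment is related to the treatment of quantum advice in~\cite{CGLQ20,Liu23}. What
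we add is the exchange of scale for subsampling in Lemma~\ref{lem:moment}, and two inductions whose loss per
scale tends to $1$.

\section{Preliminaries}
\label{sec:prelims}

This section defines the two models and states the two inequalities that we quote.

\subsection{The Models}

An input is a vector $x\in\mathbb{R}^{n}$, and $x_i$ is the \emph{key} at \emph{position} $i\in[n]$. We write
$\cmp(x_i,x_j)\in\{<,=,>\}$ for the outcome of a comparison. An algorithm \emph{decides element
distinctness} if, on every input, it reports correctly with probability at least $2/3$ whether the keys are
pairwise different. Only the order of the keys matters, so nothing changes if they are restricted to $[n]$.

\begin{definition}[Quantum Comparison Algorithms]
\label{def:quantum}
Let $S$ and $T$ be positive integers.
\begin{enumerate}[label=\arabic*.]
\item \emph{Memory.} The algorithm acts on a space $\cH=\mathbb{C}^{n}\otimes\mathbb{C}^{n}\otimes\cH'$ of
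  dimension at most $2^{S}$. Classical bits count as part of this memory.
\item \emph{Comparisons.} For three fixed unitaries $U_{<},U_{=},U_{>}$ on $\cH'$, the oracle is
  \[
    O_x=\sum_{i,j}\proj{i,j}\otimes U_{\cmp(x_i,x_j)}.
  \]
  This includes the usual two-way and three-way comparison oracles.
\item \emph{Steps.} The algorithm starts in a fixed state. Step $s$, for $1\le s\le T$, applies $O_x$ and
  then a quantum channel on $\cH$ that may depend on $s$ but not on $x$. A fixed two-outcome measurement
  gives the answer.
\end{enumerate}
\end{definition}

\begin{definition}[Comparison Branching Programs]
A \emph{program} is a directed acyclic graph with a start node. Each sink carries an answer. Every other node
carries two distinct positions $i,j$ and has one outgoing edge for each value of $\cmp(x_i,x_j)$. The program
has \emph{time} $T$ and \emph{space} $S$, for an integer $S\ge2$, if its paths have length at most $T$ and it
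has at most $2^{S}$ nodes. A \emph{randomized} program is a distribution over such programs.
\end{definition}

\paragraph{Notation.}
The \emph{uniform input} has independent keys, uniform in $[0,1]$. They are distinct with probability $1$,
and we ignore the remaining inputs. For a matrix, $\norm{\cdot}$ is the operator norm. For a random variable,
$\norm{Y}_p=(\E|Y|^{p})^{1/p}$. We write $(m)_p=m(m-1)\cdots(m-p+1)$. The symbol $\log$ has base $2$, and a
tilde hides powers of $\log n$. All other hidden constants are absolute.

\subsection{Two Inequalities}

\begin{fact}
\label{fact:chernoff}
Let $X$ be a sum of independent positive semidefinite matrices of dimension $D$, each of norm at most $L$,
and let $\mu=\norm{\E X}$. For $0<\eps\le1$ and every integer $p\ge1$,
\[
  \bigl(\E\norm{X}^{p}\bigr)^{1/p}\le(1+\eps)\mu+\frac{L}{\eps}(\ln D+p).
\]
\end{fact}

\begin{proof}
We may assume $\mu>0$. The matrix Chernoff bound~\cite[Theorem~1.1]{Tro12} states that, for $s\ge\mu$,
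\[
  \Pr[\norm X\ge s]\le D\exp\bigl(-(s\ln(s/\mu)-s+\mu)/L\bigr).
\]
The inequality $s\ln(s/\nu)-s+\nu\ge0$ with $\nu=e^{\eps}\mu$ gives
$s\ln(s/\mu)-s+\mu\ge\eps s-(e^{\eps}-1)\mu$. Also $e^{\eps}-1\le\eps(1+\eps)$. Hence $\norm X$ exceeds
$(1+\eps)\mu+(L/\eps)(\ln D+y)$ with probability at most $e^{-y}$, for every $y\ge0$. A standard exponential
variable has $p$-norm $(p!)^{1/p}\le p$, and Minkowski's inequality completes the proof.
\end{proof}

\begin{fact}
\label{fact:cheb}
Let $0<\alpha\le\beta/2$, and let $G$ be a real polynomial of degree at most $d$ with $|G|\le M$ on
$[\alpha,\beta]$. Then $|G|\le M\exp\bigl(3d\sqrt{\alpha/\beta}\bigr)$ on $[0,\alpha]$.
\end{fact}

\begin{proof}
A real polynomial of degree at most $d$ that is bounded by $1$ on $[-1,1]$ has absolute value at most
$\cosh(d\operatorname{arccosh}|w|)$ at every real $w$ with $|w|\ge1$~\cite{Riv90}. The affine map from
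$[\alpha,\beta]$ to $[-1,1]$ sends $[0,\alpha]$ to points with $1\le|w|\le1+4\alpha/\beta$. Now use
$\operatorname{arccosh}(1+z)\le\sqrt{2z}$ and $\sqrt8\le3$.
\end{proof}

\section{Close Pairs and the Weight of a Window}
\label{sec:close}

This section defines the weight and proves that correctness forces it to be large. Throughout
Sections~\ref{sec:close} and~\ref{sec:quantum}, we fix a quantum algorithm that decides element distinctness,
let $x$ be the uniform input, and assume $n\ge512$. We put
\begin{equation}
  \label{eq:params}
  \ell=\lceil\log n\rceil,\qquad \eps=1/\ell,\qquad p=S\ell.
\end{equation}

Write the channel of step $s$ as an isometry $W_s\colon\cH\to\cH\otimes\mathcal{E}_s$, where the environment
$\mathcal{E}_s$ is not used again. A \emph{window} $I$ is an interval of steps. Let $V_I$ be the product of
the maps $W_sO_x$ for $s\in I$, in the order of time, with the identity acting on earlier environments. It
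is an isometry with domain $\cH$. Its range may lie in a huge space, but its domain has dimension at most
$2^{S}$. This is our only use of the space bound.

\begin{definition}[Tie Oracles]
For a \emph{scale} $g>0$ and positions $a\ne b$, let $z_{b,a}(g)$ be the indicator of $x_b<x_a\le x_b+g$. The
\emph{tie oracle} $O_x^{b,g}$ answers ``$=$'' on $(b,a)$ and $(a,b)$ whenever $z_{b,a}(g)=1$, and otherwise
agrees with $O_x$. That is,
\begin{equation}
  \label{eq:tie}
  O_x^{b,g}=O_x+\sum_{a\ne b}z_{b,a}(g)
   \Bigl(\proj{b,a}\otimes(U_{=}-U_{<})+\proj{a,b}\otimes(U_{=}-U_{>})\Bigr).
\end{equation}
We write $V_I^{b,g}$ for $V_I$ with $O_x^{b,g}$ in place of $O_x$.
\end{definition}

A tie oracle is unitary, although it need not be the oracle of any input.

\begin{definition}[Weight]
Let $B_{I,b}(g)=V_I^{b,g}-V_I$, and define the operators
\[
  M_{I,b}(g)=B_{I,b}(g)^{\dagger}B_{I,b}(g),\qquad A_I(g)=\sum_{b=1}^{n}M_{I,b}(g)
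\]
on $\cH$. The \emph{weight} of $I$ at scale $g$ is $h_I(g)=\bigl(\E\norm{A_I(g)}^{p}\bigr)^{1/p}$.
\end{definition}

The operator norm is taken separately for each input. So the weight accounts for every state that can enter
the window, however that state depends on $x$.

\begin{lemma}
\label{lem:basic}
For every scale $g$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each $M_{I,b}(g)$ is positive semidefinite and has norm at most $4$.
\item If the window $J$ directly follows $I$, then $\sqrt{h_{I\cup J}(g)}\le\sqrt{h_I(g)}+\sqrt{h_J(g)}$.
\item $h_I(g)\le4|I|^{2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(a) holds because $B_{I,b}$ is a difference of two isometries. For~(b), write
\[
  B_{I\cup J,b}=V_J^{b,g}B_{I,b}+B_{J,b}V_I.
\]
Apply this to a unit vector and take the $\ell_2$ norm over $b$. Since $V_J^{b,g}$ and $V_I$ are isometries,
and tensoring $A_J$ with an identity does not change its norm, we get
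$\norm{A_{I\cup J}}^{1/2}\le\norm{A_I}^{1/2}+\norm{A_J}^{1/2}$ on every input. Minkowski's inequality with
exponent $2p$ gives~(b).

For~(c), it suffices by~(b) to treat a single step. Let $\Pi_b$ project onto the queries $(b,a)$ and $(a,b)$
with $x_b<x_a$. Then $O_x^{b,g}-O_x=(O_x^{b,g}-O_x)\Pi_b$, so $M_{I,b}\preceq4\Pi_b$. The projections $\Pi_b$
are mutually orthogonal, because a pair has only one lower key. Hence $\norm{A_I}\le4$.
\end{proof}

\begin{lemma}
\label{lem:forced}
The window $[T]$ of all steps satisfies $h_{[T]}(1/n)\ge n/144$.
\end{lemma}

\begin{proof}
Call $b$ \emph{good} if exactly one key $x_a$ lies in $(x_b,x_b+1/n]$. Considering only the case
$x_b\le1-1/n$, we see that this has probability at least
\[
  \Bigl(1-\frac1n\Bigr)\cdot\frac{n-1}{n}\Bigl(1-\frac1n\Bigr)^{n-2}=\Bigl(1-\frac1n\Bigr)^{n}\ge\frac14.
\]
For good $b$, let $x'$ be obtained from $x$ by lowering $x_a$ to $x_b$. No key lies between these two, so
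$O_x^{b,1/n}=O_{x'}$. The keys of $x$ are distinct and those of $x'$ are not, so the acceptance probabilities
on $x$ and $x'$ differ by at least $1/3$. On two unit vectors, the probabilities of a measurement outcome
differ by at most twice their distance. Hence the purified final states are at distance at least $1/6$. If
$\sigma$ is the initial state, this says that $\Tr\bigl(\sigma M_{[T],b}(1/n)\bigr)\ge1/36$. Summing over the
good $b$ gives $\E\norm{A_{[T]}(1/n)}\ge n/144$, and the weight is at least this expectation.
\end{proof}

The last lemma of this section is a fact about uniform points. It is the reason for measuring closeness
only upward from $x_b$: different positions $b$ then constrain different spacings.

\begin{lemma}
\label{lem:volume}
Let $Z$ be a product of indicators of the forms $\mathbf 1[x_i<x_j]$ and $z_{b,a}(g)$, involving $q$ positions
in all. Suppose that exactly $r\ge1$ distinct positions occur as the first index $b$ of a factor
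$z_{b,a}(g)$. Then, for $0<g\le1/r$, the expectation $\E Z$ is a polynomial in $g$ that has degree at most
$q$ and is divisible by $g^{r}$.
\end{lemma}

\begin{proof}
We split the expectation according to the order of the $q$ keys, and treat one order. We may assume that it
is consistent with all factors, since otherwise it contributes $0$. List the keys as $w_1<\dots<w_q$, and
change variables to the spacings $d_0=w_1$ and $d_j=w_{j+1}-w_j$ for $1\le j<q$. This change has Jacobian
$1$, and the domain becomes $\{d\ge0:\ d_0+\dots+d_{q-1}\le1\}$.

A factor $z_{b,a}(g)$ requires a run of consecutive spacings to have sum at most $g$, and this run begins with
the spacing directly above $x_b$. Let $J$ be the set of indices in these runs. The $r$ positions $b$ give $r$
different first spacings, so $|J|\ge r$. The requirements say that $(d_j)_{j\in J}\in gK$, for a bounded
polytope $K\subseteq[0,\infty)^{J}$ that does not depend on $g$. For each $b$, its longest run contains its
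other runs. So the requirements imply $\sum_{j\in J}d_j\le rg\le1$, and all of $gK$ is feasible.

Given the spacings in $J$, the other $q-|J|$ spacings range over a simplex. Integrating over it and
substituting $d_j=gv_j$ for $j\in J$, we find that this order contributes
\[
  \frac{g^{|J|}}{(q-|J|)!}\int_K\Bigl(1-g\sum_{j\in J}v_j\Bigr)^{q-|J|}\,\mathrm dv .
\]
This is a polynomial of degree at most $q$ that is divisible by $g^{r}$.
\end{proof}

\section{The Quantum Lower Bound}
\label{sec:quantum}

This section proves Theorem~\ref{thm:quantum}. We first pass from one scale to a finer one for a fixed
window, and then alternate this step with doubling the window.

\subsection{Passing to a Finer Scale}

Fix a window $I$ of length at most $t$, and drop it from the notation. For $0\le\eta\le1$, let
$y_1,\dots,y_n$ be independent bits with mean $\eta$, independent of $x$, and put
\[
  F(\eta,g)=\E\Tr\Bigl[\Bigl(\sum_{b}y_bM_b(g)\Bigr)^{p}\Bigr].
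\]

\begin{lemma}
\label{lem:moment}
For every $0<u<1/p$ there is a real polynomial $G_u$ of degree at most $4pt$ such that
$G_u(g)=F(u/g,g)$ for all $g\in[u,1/p]$.
\end{lemma}

\begin{proof}
Expanding the power and averaging over the bits gives
\[
  F(\eta,g)=\sum_{r=1}^{p}\eta^{r}F_r(g),\qquad
  F_r(g)=\sum_{(b_1,\dots,b_p)}\E\Tr\bigl[M_{b_1}(g)\cdots M_{b_p}(g)\bigr],
\]
where the second sum ranges over the tuples with exactly $r$ distinct entries. We show that on $(0,1/p]$ the
function $F_r$ is a polynomial of degree at most $4pt$ that is divisible by $g^{r}$.

Every entry of $O_x$ is a linear combination of $1$ and an indicator $\mathbf 1[x_i<x_j]$. Substitute
\eqref{eq:tie} into $V^{b,g}$ and expand. The term without a factor $z_{b,a}(g)$ is $V$, and it cancels in
$B_b(g)$. So every entry of $B_b(g)$ is a linear combination of products of at most $t$ indicators, with
coefficients that depend on neither $x$ nor $g$. Each product contains a factor $z_{b,a}(g)$, and contains no
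such factor with another first index.

The trace above is formed from $2p$ factors $B_{b_i}(g)$ or their adjoints. It is therefore a linear
combination of products of at most $2pt$ indicators, which involve at most $4pt$ positions. In each product,
the first indices that occur are exactly the $r$ distinct entries of the tuple. Since $1/p\le1/r$,
Lemma~\ref{lem:volume} gives the claim about $F_r$.

Now let $G_u(g)=\sum_ru^{r}F_r(g)/g^{r}$. This is a polynomial of degree at most $4pt$, and it equals
$F(u/g,g)$ on $[u,1/p]$. It is real on this interval, so its coefficients are real.
\end{proof}

\begin{lemma}
\label{lem:finer}
Let $0<\gamma\le\eps^{2}/(pt^{2})$, and suppose that $h(g)\le\lambda g$ for all $g\in[\gamma,1/p]$. Then, for
all $0<u\le\gamma$,
\[
  h(u)\le e^{14\eps}\Bigl(\lambda u+\frac{8p}{\eps}\Bigr).
\]
\end{lemma}

\begin{proof}
We bound $G_u$ on $[\gamma,1/p]$ and extrapolate to the point $u$.

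\emph{Subsampling.} Let $g\in[\gamma,1/p]$ and $\eta=u/g\le1$. For a fixed input, the matrices $y_bM_b(g)$ are
independent and have norm at most $4$, and their sum has expectation $\eta A(g)$. Their dimension $D$
satisfies $\ln D\le S\le p$. By Fact~\ref{fact:chernoff},
\[
  \E_y\Bigl\lVert\sum_by_bM_b(g)\Bigr\rVert^{p}\le\Bigl((1+\eps)\eta\norm{A(g)}+\frac{8p}{\eps}\Bigr)^{p}.
\]
A trace is at most $2^{S}$ times the norm. We average over $x$, apply Minkowski's inequality, and use
$\eta h(g)\le\lambda u$. This gives
\[
  0\le G_u(g)\le2^{S}\Bigl((1+\eps)\lambda u+\frac{8p}{\eps}\Bigr)^{p}
  \qquad(\gamma\le g\le1/p).
\]

\emph{Extrapolation.} Apply Fact~\ref{fact:cheb} with $\alpha=\gamma$, $\beta=1/p$, and $d=4pt$. It applies
because $\gamma\le\eps^{2}/p\le1/(2p)$, and it loses the factor
$\exp(12pt\sqrt{p\gamma})\le e^{12\eps p}$. At $g=u$ all bits equal $1$, so
\[
  h(u)^{p}\le\E\Tr\bigl[A(u)^{p}\bigr]=G_u(u)
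   \le2^{S}e^{12\eps p}\Bigl((1+\eps)\lambda u+\frac{8p}{\eps}\Bigr)^{p}.
\]
Take $p$-th roots. By~\eqref{eq:params} we have $2^{S/p}\le e^{\eps}$, and also $1+\eps\le e^{\eps}$.
\end{proof}

\subsection{Induction over the Scales}

Windows of length $2^{k}$ are matched with the scale $g_k=\eps^{2}/(p\,4^{k})$.

\begin{lemma}
\label{lem:induction}
Let $0\le k\le\ell$. Every window $I$ of length at most $2^{k}$ satisfies
\[
  h_I(g)\le64e^{14}S^{2}\ell^{6}\cdot4^{k}g\qquad(g_k\le g\le1/p).
\]
\end{lemma}

\begin{proof}
Let $\rho_k$ be the supremum of $h_I(g)/(4^{k}g)$ over these windows and scales, and let
$C=32p^{2}/\eps^{3}$. By Lemma~\ref{lem:basic}(c), $\rho_0\le4/g_0=4p/\eps^{2}\le C$. We show that
\begin{equation}
  \label{eq:recursion}
  \rho_{k+1}\le e^{14\eps}(\rho_k+C).
\end{equation}

Let $|I|\le2^{k}$ and $g_{k+1}\le u\le g_k$. Lemma~\ref{lem:finer} applies with $t=2^{k}$, $\gamma=g_k$, and
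$\lambda=4^{k}\rho_k$. Since $4^{k}u\ge\eps^{2}/(4p)$, its additive term satisfies
$8p/\eps\le C\cdot4^{k}u$. Hence
\[
  h_I(u)\le e^{14\eps}(\rho_k+C)\,4^{k}u.
\]
The same bound holds for $g_k\le u\le1/p$, by the definition of $\rho_k$. A window of length at most
$2^{k+1}$ consists of at most two windows of length at most $2^{k}$. By Lemma~\ref{lem:basic}(b), its weight is at
most $4$ times this bound, which proves~\eqref{eq:recursion}.

It follows that $\rho_k\le e^{14\eps k}(k+1)C$. For $k\le\ell=1/\eps$, this is at most
$e^{14}\cdot2\ell\cdot32p^{2}\ell^{3}=64e^{14}S^{2}\ell^{6}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
If $T>n$ or $p>n$, then $TS\ge n/\ell$ and we are done. Otherwise let $k=\lceil\log T\rceil\le\ell$, so that
$T\le2^{k}<2T$. Lemmas~\ref{lem:basic}(c) and~\ref{lem:forced} give $T^{2}\ge n/576$. Since $\ell\ge9$,
\[
  g_k\le\frac{1}{S\ell^{3}T^{2}}\le\frac{576}{\ell^{3}n}\le\frac1n\le\frac1p.
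\]
So Lemma~\ref{lem:induction} applies to the window $[T]$ at scale $1/n$. With Lemma~\ref{lem:forced},
\[
  \frac{n}{144}\le h_{[T]}(1/n)\le64e^{14}S^{2}\ell^{6}\cdot\frac{4T^{2}}{n}.
\]
Therefore $TS=\Omega(n/\ell^{3})$.
\end{proof}

\section{The Classical Lower Bound}
\label{sec:classical}

This section proves Theorem~\ref{thm:classical}. Two positions are \emph{adjacent in} a set $U$ of positions
if both lie in $U$ and no key of $U$ lies strictly between their keys. They are \emph{adjacent} if they are
adjacent in $[n]$. We begin with the standard reduction to counting such pairs~\cite{BFM87}.

\begin{lemma}
\label{lem:adjacent}
If a randomized program decides element distinctness, then some program in its support compares at least
$(n-1)/3$ distinct adjacent pairs in expectation over the uniform input.
\end{lemma}

\begin{proof}
Fix an input with distinct keys and an adjacent pair. Making the two keys equal changes the correct answer,
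and it changes the outcome of no other comparison. The acceptance probability must change by at least $1/3$,
so the pair is compared with probability at least $1/3$. Sum over the $n-1$ adjacent pairs and average over
the input.
\end{proof}

Fix this program, let $x$ be uniform, and let $2\le p\le n$ be an integer chosen later. For a node $v$, the
\emph{run} $(v,t)$ starts at $v$ and follows the input for $t$ steps, or until it reaches a sink. It is defined
on every input, whether or not the program reaches $v$ on that input. Let $X(v,t)$ be the number of distinct
adjacent pairs that it compares, and put
\[
  \mu(t)=\max_v\Bigl((n)_p\,\E\bigl[(X(v,t))_p\bigr]\Bigr)^{1/p}.
\]

\subsection{An Identity for Adjacent Pairs}

\begin{definition}[Probes]
A \emph{probe} lists all positions as $u_1,\dots,u_n$ without repetition, where $u_{j+1}$ is determined by
$u_1,\dots,u_j$ and the relative order of their keys. A probe \emph{simulates} a run by following it and
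listing, before each comparison, those of its two positions that are not yet listed.
\end{definition}

\begin{lemma}
\label{lem:gaps}
Let a probe begin by simulating the run $(v,t)$, and let $\max\{2t,p\}\le m\le n$. Let $X_m$ be the number of
distinct pairs that the run compares and that are adjacent in $\{u_1,\dots,u_m\}$. Then
\[
  (m)_p\,\E\bigl[(X_m)_p\bigr]=(n)_p\,\E\bigl[(X(v,t))_p\bigr],
  \qquad\text{and}\qquad
  \norm{X_m}_p\le p+\frac{\mu(t)}{(m)_p^{1/p}}.
\]
\end{lemma}

\begin{proof}
Let $m\le j<n$, and condition on $u_1,\dots,u_j$ and the relative order of their keys. This event is a
condition on the relative order at $j$ fixed positions, and it determines the run, $X_j$, and $u_{j+1}$. So
the key at $u_{j+1}$ falls into each of the $j+1$ gaps with equal probability. The pairs counted by $X_j$
bound different gaps. Hence $X_{j+1}=X_j-1$ with probability $X_j/(j+1)$, and otherwise $X_{j+1}=X_j$. Since
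$X\cdot(X-1)_p=(X-p)\cdot(X)_p$, the conditional expectation of $(X_{j+1})_p$ is
\[
  (X_j)_p\Bigl(1-\frac{p}{j+1}\Bigr)=(X_j)_p\,\frac{(j)_p}{(j+1)_p}.
\]
So $(j)_p\,\E[(X_j)_p]$ is constant for $m\le j\le n$, and $X_n=X(v,t)$. This proves the identity. The bound
follows from Minkowski's inequality, because $\max\{X-p,0\}^{p}\le(X)_p$ for every integer $X\ge0$.
\end{proof}

The right-hand side of the identity does not depend on the probe. We use this freedom to list the second
half of a run before the first.

\begin{lemma}
\label{lem:double}
If $p\le4t\le n$, then
$\displaystyle\frac{\mu(2t)}{2t}\le2^{S/p}\Bigl(\frac{\mu(t)}{t}+4p\Bigr)$.
\end{lemma}

\begin{proof}
Fix a node $v$, and let $m=4t$ and $\theta=p+\mu(t)/(m)_p^{1/p}$. Consider the probe that simulates the run
$(v,2t)$ and then lists the remaining positions in increasing order of index. Let $U$ be the set of its first
$m$ positions. Let $Y$, $Y_1$, and $Y_2$ count the distinct pairs adjacent in $U$ that are compared in the
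whole run, in its first $t$ steps, and in its last $t$ steps. Then $Y\le Y_1+Y_2$.

\emph{First Half.} The probe begins by simulating $(v,t)$, so Lemma~\ref{lem:gaps} gives
$\norm{Y_1}_p\le\theta$.

\emph{Second Half.} For each node $w$, consider the probe that simulates $(w,t)$, then simulates $(v,t)$, and
then lists the remaining positions in increasing order of index. Let $U_w$ be the set of its first $m$
positions, and let $Y^{w}$ count the distinct pairs that $(w,t)$ compares and that are adjacent in $U_w$.
Lemma~\ref{lem:gaps} gives $\norm{Y^{w}}_p\le\theta$. On an input where $(v,t)$ ends at $w$, the two
simulations together list exactly the positions of the run $(v,2t)$. On such an input $U_w=U$ and
$Y^{w}=Y_2$. Hence
\[
  \E\bigl[Y_2^{p}\bigr]\le\sum_w\E\bigl[(Y^{w})^{p}\bigr]\le2^{S}\theta^{p}.
\]

Thus $\norm Y_p\le2\cdot2^{S/p}\theta$. The identity of Lemma~\ref{lem:gaps} for the run $(v,2t)$, with
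$(Y)_p\le Y^{p}$ and $(m)_p\le m^{p}$, now gives
\[
  \Bigl((n)_p\,\E\bigl[(X(v,2t))_p\bigr]\Bigr)^{1/p}
   \le(m)_p^{1/p}\,\norm Y_p\le2\cdot2^{S/p}\bigl(4pt+\mu(t)\bigr).
\]
Take the maximum over $v$ and divide by $2t$.
\end{proof}

\subsection{Induction over the Scales}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Let $n\ge4$. Lemma~\ref{lem:adjacent} gives $T\ge(n-1)/3\ge n/4$, which proves the theorem for $S>n$. So let
$S\le n$, and now put $\ell=\lceil\log(2n/S)\rceil$ and $p=S\ell$. We show that $TS\ell^{2}=\Omega(n^{2})$.
If $p>n/2$, this follows from $T\ge n/4$, so assume $p\le n/2$.

Let $t_0=\lceil p/4\rceil$ and $t_j=2^{j}t_0$. A run of length $t_0<p$ compares fewer than $p$ pairs, so
$\mu(t_0)=0$. Let $k$ be the largest index with $2t_k\le n$, and let $t=t_k$. Then $n/4<t\le n/2$, and
$k\le\ell$ because $2^{k}\le2n/p$. Applying Lemma~\ref{lem:double} to $t_0,\dots,t_{k-1}$ gives
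\[
  \frac{\mu(t)}{t}\le2^{kS/p}\cdot4pk\le8p\ell.
\]
We have $(n)_p^{1/p}\ge(n!)^{1/n}\ge n/e$. So Lemma~\ref{lem:gaps} with $m=n$ shows that every node $v$
satisfies
\[
  \norm{X(v,t)}_p\le p+4e\,p\ell\le12p\ell.
\]

Cut the computation into windows of length $t$. There are at most $4T/n+1\le8T/n$ of them. Whichever node a
window starts from, it compares at most $\max_vX(v,t)$ distinct adjacent pairs, and
\[
  \E\max_vX(v,t)\le\Bigl(\sum_v\E\bigl[X(v,t)^{p}\bigr]\Bigr)^{1/p}\le2^{S/p}\cdot12p\ell\le24S\ell^{2}.
\]
By Lemma~\ref{lem:adjacent}, $(n-1)/3\le192\,TS\ell^{2}/n$, as required.
\end{proof}

\begin{remark}
Correctness enters the two proofs only through Lemmas~\ref{lem:forced} and~\ref{lem:adjacent}. Both theorems
therefore also hold for deciding whether two lists of $n/2$ keys have a common key, the claw problem
of~\cite{BDH05}. It suffices to count, in these two lemmas, only the pairs with one position in each list.
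By symmetry, this keeps at least half of the expected count.
\end{remark}

\section{Discussion}
\label{sec:discussion}

Theorem~\ref{thm:quantum} determines the quantum exponent in subpolynomial space, and
Theorem~\ref{thm:classical} determines the classical tradeoff up to a factor $\log^{2}n$. In the quantum
bound, the space enters twice. It gives the additive term $8p/\eps$ in Lemma~\ref{lem:finer}. It also
shortens the windows to which that lemma applies, since a moment of order $p$ constrains up to $p$ intervals
and is known to be a polynomial only for $g\le1/p$. The first use looks unavoidable, because an incoming
state can name many close pairs. Removing the second would prove the remaining case of the proposal of
Buhrman et al.

\begin{conjecture}[\cite{BDH05}]
For every $S$, a bounded-error quantum comparison algorithm for element distinctness satisfies
$T^{2}S\ge n^{2-o(1)}$.
\end{conjecture}

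In the classical bound, one logarithm comes from adding $4p$ at every scale, and the other from paying for
the whole memory at every scale, which leads to the choice $p=S\ell$. The conjecture $TS=\Omega(n^{2})$
of~\cite{BFK81} remains open. Finally, both proofs use that a comparison reveals only order, so they give no
bound for algorithms that read the values of the keys.

\begin{thebibliography}{BBBV97}
\small

\bibitem[Aar21]{Aar21} S.~Aaronson. Open problems related to quantum query complexity.
\emph{ACM Trans. Quantum Comput.}, 2(4), 2021.

\bibitem[Amb07]{Amb07} A.~Ambainis. Quantum walk algorithm for element distinctness.
\emph{SIAM J. Comput.}, 37(1), 2007.

\bibitem[AS04]{AS04} S.~Aaronson and Y.~Shi. Quantum lower bounds for the collision and the element
distinctness problems. \emph{J. ACM}, 51(4), 2004.

\bibitem[BBBV97]{BBBV97} C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses of
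quantum computing. \emph{SIAM J. Comput.}, 26(5), 1997.

\bibitem[BBC+01]{BBC01} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de~Wolf. Quantum lower bounds by
polynomials. \emph{J. ACM}, 48(4), 2001.

\bibitem[BCM13]{BCM13} P.~Beame, R.~Clifford, and W.~Machmouchi. Element distinctness, frequency moments, and
sliding windows. In \emph{FOCS}, 2013.

\bibitem[BCWZ99]{BCWZ99} H.~Buhrman, R.~Cleve, R.~de~Wolf, and C.~Zalka. Bounds for small-error and
zero-error quantum algorithms. In \emph{FOCS}, 1999.

\bibitem[BDH+05]{BDH05} H.~Buhrman, C.~D\"urr, M.~Heiligman, P.~H{\o}yer, F.~Magniez, M.~Santha, and
R.~de~Wolf. Quantum algorithms for element distinctness. \emph{SIAM J. Comput.}, 34(6), 2005. The tradeoff is
proposed in Section~8 of arXiv:quant-ph/0007016 (2000).

\bibitem[BFK+81]{BFK81} A.~Borodin, M.~Fischer, D.~Kirkpatrick, N.~Lynch, and M.~Tompa. A time-space tradeoff
for sorting on non-oblivious machines. \emph{J. Comput. Syst. Sci.}, 22, 1981.

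\bibitem[BFM+87]{BFM87} A.~Borodin, F.~Fich, F.~Meyer auf der Heide, E.~Upfal, and A.~Wigderson. A time-space
tradeoff for element distinctness. \emph{SIAM J. Comput.}, 16(1), 1987.

\bibitem[BSSV03]{BSSV03} P.~Beame, M.~Saks, X.~Sun, and E.~Vee. Time-space trade-off lower bounds for
randomized computation of decision problems. \emph{J. ACM}, 50(2), 2003.

\bibitem[CDX+24]{CDX24} C.-F.~Chen, J.~Docter, M.~Xu, A.~Bouland, and P.~Hayden. Efficient unitary
$T$-designs from random sums. arXiv:2402.09335, 2024.

\bibitem[CGLQ20]{CGLQ20} K.-M.~Chung, S.~Guo, Q.~Liu, and L.~Qian. Tight quantum time-space tradeoffs for
function inversion. In \emph{FOCS}, 2020.

\bibitem[CGTV24]{CGTV24} C.-F.~Chen, J.~Garza-Vargas, J.~Tropp, and R.~van~Handel. A new approach to strong
convergence. arXiv:2405.16026, 2024.

\bibitem[DZ26]{DZ26} M.~Ding and M.~Zhandry. Compressed oracle duality: A simple framework for knowing what
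quantum adversaries know. arXiv:2611.00609, 2026.

\bibitem[GJX26]{GJX26} M.~Gao, Z.~Ji, and Z.~Xie. Quantum query advantage requires space. arXiv:2609.29497,
2026.

\bibitem[Gro96]{Gro96} L.~Grover. A fast quantum mechanical algorithm for database search. In \emph{STOC},
1996.

\bibitem[HHL26]{HHL26} Z.~Hao, Z.~Huang, and Q.~Liu. On the need for (quantum) memory with short outputs.
2026.

\bibitem[HM23]{HM23} Y.~Hamoudi and F.~Magniez. Quantum time-space tradeoff for finding multiple collision
pairs. \emph{ACM Trans. Comput. Theory}, 15, 2023.

\bibitem[K\v{S}W07]{KSW07} H.~Klauck, R.~\v{S}palek, and R.~de~Wolf. Quantum and classical strong direct
product theorems and optimal time-space tradeoffs. \emph{SIAM J. Comput.}, 36(5), 2007.

\bibitem[Liu23]{Liu23} Q.~Liu. Non-uniformity and quantum advice in the quantum random oracle model. In
\emph{EUROCRYPT}, 2023.

\bibitem[MZ26]{MZ26} F.~Magniez and S.~Zur. Tight time-space lower bounds for collision finding and element
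distinctness under label symmetry. arXiv:2609.10808, 2026.

\bibitem[PR98]{PR98} J.~Pagter and T.~Rauhe. Optimal time-space trade-offs for sorting. In \emph{FOCS}, 1998.

\bibitem[Riv90]{Riv90} T.~Rivlin. \emph{Chebyshev Polynomials}. Wiley, second edition, 1990.

\bibitem[Tro12]{Tro12} J.~Tropp. User-friendly tail bounds for sums of random matrices.
\emph{Found. Comput. Math.}, 12(4), 2012.

\bibitem[Wan26]{Wan26} S.~Wang. The movement complexity of sorting. arXiv:2611.01157, 2026.

\bibitem[Yao94]{Yao94} A.~C.-C.~Yao. Near-optimal time-space tradeoff for element distinctness.
\emph{SIAM J. Comput.}, 23(5), 1994. Preliminary version in \emph{FOCS}, 1988.

\end{thebibliography}
\end{document}
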